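\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{abstract}
Let $X$ be a real curve of genus $g$ and let $\rho=g-(r+1)(g-d+r)$ be the Brill--Noether number. Given a real divisor of degree $d$ that is odd on $k$ real circles, we prove that there is another, of the same degree and with the same odd circles, that moves in a linear system of dimension at least $r$, provided $\rho\geq k+c_r\log_2 g$. The constant $c_r$ is explicit and the bound is sharp up to the logarithm. In particular, the largest real gonality in genus $g$ is $g/2+O(\log g)$. The proof studies the real Abel--Jacobi map by means of an Euler class in Morava $E$-theory.
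\end{abstract}

\title{Symmetric products of a real curve and the existence of real special divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real algebraic curves, Brill--Noether theory, gonality, symmetric products of a curve, Morava $E$-theory}

\maketitle

\section{Introduction}

Fix a compact connected Riemann surface $X$ of genus $g\geq 2$. For integers $d$ and $r\geq 1$, the \emph{Brill--Noether number} is
$$\rho=\rho(g,r,d):=g-(r+1)(g-d+r).$$
Kempf \cite{Ke} and Kleiman--Laksov \cite{KL} proved that if $\rho\geq 0$, then $X$ carries a divisor $D$ of degree $d$ with $h^0(D)\geq r+1$. Griffiths--Harris \cite{GrH} proved that if $\rho<0$, then a general curve carries none. So the \emph{gonality} of $X$, the least degree of a non-constant map to $\C P^1$, is at most $\lfloor (g+3)/2\rfloor$, with equality in general.

Now let $\tau$ be an anti-holomorphic involution of $X$. The pair $(X,\tau)$ is a \emph{real curve}, and a divisor is \emph{real} if $\tau(D)=D$. The existence problem of real Brill--Noether theory asks when the divisor above can be chosen real. Its first case is to bound the \emph{real gonality}, the least degree of a non-constant map $X\to\C P^1$ that intertwines $\tau$ with complex conjugation. The condition $\rho\geq0$ is not sufficient. For example, a real canonical curve of genus $4$ on an ellipsoid has two pencils of degree $3$, and $\tau$ exchanges them.

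The Riemann--Roch theorem gives only a bound of size $g$ on the real gonality. If $g+2$ is a power of two and $X$ has real points, Coppens--Martens \cite{CM} obtain the bound $g/2+1$; these are the even genera in which a general curve has an odd number of minimal pencils. If the real locus consists of $n$ circles and separates $X$, Gabard \cite{Ga} obtains $(g+n+1)/2$, which is close to $g/2$ only when $n$ is small. See \cite{Ch,CH} for further work on the problem. To our knowledge, no bound of the form $(\frac12+o(1))g$ was known for all real curves, or even for those with $g+1$ real circles.

In this paper we solve the existence problem up to a logarithmic error, for each fixed $r$ and every topological type. Prescribe a set of $k$ real circles, with $k\equiv d \bmod 2$, on which $D$ is to have odd degree. We prove that a real divisor with $h^0(D)\geq r+1$ and with these odd circles exists whenever
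\begin{equation}\label{threshold}
\rho\;\geq\; k+c_r\log_2 g ,
\end{equation}
where $c_r$ depends only on $r$ (Theorem \ref{main}). On the other hand, it need not exist if $\rho<k-1$ (Proposition \ref{sharp}). It follows that every real curve has real gonality less than
$$\tfrac12 g+12\log_2 g+3 .$$
We do not know whether the logarithm can be replaced by a constant.

\subsection{Outline of the proof}

Let $SP^d(X)$ be the $d$-fold symmetric product. We are looking for a fibre of dimension at least $r$ of the real Abel--Jacobi map
$$aj: SP^d(X)^\tau\to Pic_d(X)^\tau .$$
The mod 2 cohomology ring of each component of $SP^d(X)^\tau$ was determined by Baird \cite{B}, in his work on real Higgs bundles. His method has two steps. He compares $SP^d(X)^\tau$ with a simple model, the product of the real Picard variety and a real projective space. He then takes a real divisor apart into points on real circles and conjugate pairs, and finds that the $k$ odd circles split off, leaving a curve of genus $g-k$. Both steps have analogues below, and we follow him in treating $g-k$ as the effective genus.

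In \S\ref{family} we move single points along the even circles and conjugate pairs along loops. This sweeps out a family of real divisors over a torus $Y$ of dimension $2q\approx g-k$. We show that the pull-back of $aj$ to $Y$ is cut out of the model $Y\times\R P^{N-1}$ by a bundle map
$$\phi:\R^N\to L_1\oplus\dots\oplus L_q\oplus\R^{N'},$$
where the $L_s$ are \emph{complex} line bundles. The map $\phi$ is only real linear, but the complex structure on the $L_s$ lets us use complex oriented cohomology theories.

If all fibres of $aj$ over $Y$ have dimension less than $r$, then a certain Euler class on $Y\times(\R P^{N-1})^{r+1}$ vanishes. This class is a sum of monomials with multinomial coefficients, of which mod 2 cohomology sees only the parity. In \S\ref{euler} we evaluate it instead in Morava $E$-theory of height $r+1$. There the integer $2$ behaves like a non-zero form of degree $2^{r+1}-1$ in the hyperplane classes. So a coefficient divisible by exactly $2^\nu$ is still visible, at a cost of $O(\nu)$ dimensions, and $\nu=O(\log g)$. In \S\ref{results} we combine these results to obtain (\ref{threshold}).

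Describing special divisors as a degeneracy locus goes back to \cite{Ke,KL}. The use of complex oriented Euler classes on a product of two real projective spaces is due to Astey \cite{As} and Davis \cite{Da}, who proved non-immersion theorems in this way. For $r=1$, the calculation in \S\ref{euler} is a coarse form of that of Davis. The use of Drinfeld's level structures in $E$-theory is familiar from Hopkins--Kuhn--Ravenel \cite{HKR}.

\section{Real curves and their divisors}\label{background}

The facts recalled here can be found in Gross--Harris \cite{GH}. The fixed set $X^\tau$ consists of $n$ disjoint \emph{real circles}. Put $a=0$ if it separates $X$ and $a=1$ otherwise. The \emph{type} $(g,n,a)$ determines $(X,\tau)$ up to homeomorphism. The types that occur are those with $a=0$, $1\leq n\leq g+1$, $n\equiv g+1 \bmod 2$, and those with $a=1$, $0\leq n\leq g$. The quotient $X/\tau$ is a surface of Euler characteristic $1-g$ with $n$ boundary circles. It is orientable exactly when $a=0$, and $X\setminus X^\tau$ is the orientation double cover of its interior.

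If $D$ is a real divisor, then $\tau$ lifts to an anti-linear involution of $\cO(D)$, and the invariant sections form a real vector space of dimension $h^0(D)$. A real circle is \emph{odd} for $D$ if the part of $D$ supported on it has odd degree, and \emph{even} otherwise. The real line bundle $\cO(D)^\tau$ is a M\"obius band over the odd circles and is trivial over the even ones. If $n\geq1$, the components of $Pic_d(X)^\tau$ correspond to the possible sets of odd circles, which are the sets of cardinality $k\equiv d\bmod 2$.

\begin{lem}\label{loops}
For some $p\geq 0$ with $2p\geq g-n-1$, there are smooth simple closed curves $\gamma_1,\delta_1,\dots,\gamma_p,\delta_p$ in $X$ such that $\gamma_i$ meets $\delta_i$ transversally in a single point, and the $2p$ sets $\gamma_i\cup\delta_i$ and $\tau(\gamma_i\cup\delta_i)$ are pairwise disjoint.
\end{lem}

\begin{proof}
If $a=0$, then $X/\tau$ is orientable of genus $p=(g+1-n)/2$. If $a=1$, then $X/\tau$ is a connected sum of $g+1-n$ projective planes with $n$ discs removed, so its interior contains an orientable subsurface of genus $p=\lfloor (g-n)/2\rfloor$. In both cases the double cover is trivial over an orientable subsurface of genus $p$. Lift the standard curves on its handles to one sheet.
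\end{proof}

\begin{lem}\label{general}
If $\rho(g,r,d)<0$, then in each type of genus $g\geq 0$ there is a real curve on which every divisor of degree $d$, real or not, has $h^0\leq r$.
\end{lem}

\begin{proof}
For $g\leq1$ this follows from Riemann--Roch. For $g\geq2$, take the Kuranishi family of a real curve of the given type. By \cite{GrH}, the fibres that carry a divisor of degree $d$ with $h^0>r$ lie over a proper analytic subset of the base. The real points of the base form a totally real submanifold of half the dimension, so they are not contained in that subset. Nearby real fibres have the same type.
\end{proof}

\section{The real Abel--Jacobi map over a torus}\label{family}

Let $Y_q:=(S^1\times S^1)^q$. For $1\leq s\leq q$, let $L_s$ be the pull-back to $Y_q$ of the complex line bundle of degree one on the $s$-th factor. We write $\R^N$ and $\C^N$ for trivial bundles.

\subsection{Line bundles on a torus}

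\begin{lem}\label{mobius}
There are real line bundles $\mu_0,\dots,\mu_{2m}$ on $Y_m$ such that
$$\mu_0\oplus\dots\oplus\mu_{2m}\cong L_1\oplus\dots\oplus L_m\oplus\R .$$
Each $\mu_i$ is the pull-back of the M\"obius band under a map $Y_m\to S^1$.
\end{lem}

\begin{proof}
The last statement holds for any real line bundle on a torus, because $w_1$ lifts to an integral class. The first is clear for $m=0$. Suppose it holds for $m-1$, and let $\lambda,\lambda'$ be the M\"obius bands over the two circles of the last factor of $Y_m$. The bundle $\lambda\oplus\lambda'\oplus(\lambda\otimes\lambda')$ on $S^1\times S^1$ has $w_1=0$ and $w_2\neq0$. Oriented bundles of rank three on a surface are classified by $w_2$, so it is isomorphic to $L_m\oplus\R$. The complex line bundle $\mu_0\otimes\C$ is trivial, since its Chern class is torsion. Therefore
$$\mu_0\otimes\big(\lambda\oplus\lambda'\oplus(\lambda\otimes\lambda')\big)\cong (\mu_0\otimes_\R L_m)\oplus\mu_0\cong L_m\oplus\mu_0 .$$
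Replace $\mu_0$ by the three line bundles on the left.
\end{proof}

\subsection{A family of real divisors}

\begin{prop}\label{model}
Let $D$ be a real divisor of degree $d$ with $k$ odd circles, and suppose that $0\leq 2q\leq g-k-2$. Then there are real divisors $D_t$, for $t\in Y_q$, with the same degree and the same odd circles as $D$, and a map of real vector bundles over $Y_q$
$$\phi:\R^N\to L_1\oplus\dots\oplus L_q\oplus\R^{N'},\qquad 2q+N'-N=g-d-1,$$
such that $\dim\ker\phi_t=h^0(D_t)$ for all $t$.
\end{prop}

\begin{proof}
Let $S_1,\dots,S_{n-k}$ be the even circles of $D$, take the curves of Lemma \ref{loops}, and put
$$Y':=\prod_{i=1}^{n-k}S_i\times\prod_{i=1}^p(\gamma_i\times\delta_i).$$
A point $t\in Y'$, with coordinates $z_i\in S_i$ and $(u_i,v_i)\in\gamma_i\times\delta_i$, determines the effective real divisor
$$Z_t:=\sum_i z_i+\sum_i\big(u_i+v_i+\tau(u_i)+\tau(v_i)\big).$$
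Fix $t_0\in Y'$ and set $D_t:=D-Z_{t_0}+Z_t$. This has the same degree and odd circles as $D$.

Choose a sum $B$ of distinct conjugate pairs of non-real points, avoiding all the loops. Take it so large that $G:=D-Z_{t_0}+B$ has $H^1(\cO(G))=0$. Observe that every $S_i$ is odd for $G$. The spaces $H^0(\cO(G+Z))$ form a holomorphic vector bundle as $Z$ varies in a symmetric product of $X$. Hence
$$V_t:=H^0(\cO(G+Z_t))^\tau,\qquad W_t:=H^0(\cO(G+Z_t)|_B)^\tau$$
are real vector bundles over $Y'$. The restriction map $V_t\to W_t$ has kernel $H^0(\cO(D_t))^\tau$, and $\mathrm{rank}\,W-\mathrm{rank}\,V=g-d-1$ by Riemann--Roch. The bundle $W$ is trivial, because $Z_t$ never meets $B$.

To identify $V$, use the exact sequence
$$0\to H^0(\cO(G))^\tau\to V_t\to H^0(\cO(G+Z_t)|_{Z_t})^\tau\to0 .$$
The first term is a trivial bundle. The last splits according to the disjoint pieces of the support of $Z_t$.
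\begin{itemize}
\item The point $z_i$ contributes the real part of the fibre of $\cO(G)\otimes TX$ at $z_i$. This is the M\"obius band over $S_i$, since $S_i$ is odd for $G$ and $TS_i$ is trivial.
\item The divisor $u_i+v_i$ and its conjugate together contribute the real bundle underlying the complex bundle $H^0(\cO(G+u_i+v_i)|_{u_i+v_i})$. This is an extension of $\cO(G+u_i+v_i)|_{v_i}$ by $\cO(G+u_i)|_{u_i}$. The latter is pulled back from $\gamma_i$, so it is trivial. The former is the tensor product of a bundle pulled back from $\delta_i$ with the restriction of $\cO(\mathrm{diagonal})$ from $X\times X$. So it has degree $\gamma_i\cdot\delta_i=\pm1$ on $\gamma_i\times\delta_i$, and we orient this torus to make the degree one.
\end{itemize}

If $n>k$, let $m:=\lfloor (n-k-1)/2\rfloor$. Lemma \ref{mobius} gives a map $Y_m\to\prod_i S_i$, constant in any unused factor, that pulls back the sum of the M\"obius bands to $L_1\oplus\dots\oplus L_m$ plus a trivial bundle. If $n=k$, let $m:=0$. In both cases we obtain a map $Y_{m+p}\to Y'$, and
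$$2(m+p)\geq(n-k-2)+(g-n-1)\geq 2q-1 .$$
So $q\leq m+p$, and we may restrict to the first $q$ factors. Over $Y_q$, the bundle $V$ is the sum of $L_1\oplus\dots\oplus L_q$ and a trivial bundle.

Finally, $L_s\oplus\overline{L}_s$ is trivial, and $\overline L_s\cong L_s$ as real bundles. So we may take $\phi$ to be the direct sum of $V\to W$ and the identity of $\overline L_1\oplus\dots\oplus\overline L_q$.
\end{proof}

\section{Euler classes on products of real projective spaces}\label{euler}

\subsection{Morava $E$-theory and level structures}

Fix $h\geq 2$ and let $\K$ be an algebraic closure of $\mathbb F_2$. Let $E$ be the Morava $E$-theory of a formal group of height $h$ over $\K$. It is an even periodic spectrum, and it has the structure of a commutative $S$-algebra by Goerss--Hopkins \cite{GoH}. The ring $E^0=W(\K)[[u_1,\dots,u_{h-1}]]$ is regular local of dimension $h$.

Using periodicity, we choose a complex orientation with Thom classes in degree zero. A complex vector bundle $U$ then has an Euler class $e(U)$ in degree zero. It is multiplicative in direct sums, and it vanishes if $U$ has a nowhere zero section. For line bundles, $e(L\otimes L')=e(L)+_Fe(L')$, where the formal group law $F$ is a universal deformation. Write $[2](x)=x+_Fx$.

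We need the following result of Drinfeld \cite[Proposition 4.3]{Dr}.

\begin{thm}\label{drinfeld}
There is a finite $E^0$-algebra $\cD$ with the following properties. It is a regular local ring of dimension $h$, with residue field $\K$ and maximal ideal $\fm$. There is a homomorphism $\xi:(\Z/2)^h\to(\fm,+_F)$ that sends the standard basis to generators $\xi_1,\dots,\xi_h$ of $\fm$, and $\prod_v(x-\xi(v))$ divides $[2](x)$ in $\cD[[x]]$.
\end{thm}

The associated graded ring of $\cD$ is the polynomial ring $\K[\bar\xi_1,\dots,\bar\xi_h]$. Denote by $\mathrm{in}(f)$ the initial form of a non-zero element $f\in\cD$, so that $\mathrm{in}(ff')=\mathrm{in}(f)\,\mathrm{in}(f')$. Both $[2](x)$ and $\prod_v(x-\xi(v))$ have Weierstrass degree $2^h$, so their quotient is a unit. Comparing coefficients of $x$ shows that $2$ is a unit times $\prod_{v\neq0}\xi(v)$. Up to a non-zero scalar, therefore,
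\begin{equation}\label{two}
\mathrm{in}(2)=\prod_{\emptyset\neq J\subseteq\{1,\dots,h\}}\ \sum_{i\in J}\bar\xi_i .
\end{equation}
This polynomial has degree $2^{h-1}$ in each variable.

\begin{lem}\label{initial}
Let $f\in\cD$ be non-zero. If $\mathrm{in}(f)$ has degree less than $m$ in each variable, then $f\notin(\xi_1^m,\dots,\xi_h^m)$.
\end{lem}

\begin{proof}
The ring $\cD/(\xi_1^m,\dots,\xi_h^m)$ has length $m^h$, because the $\xi_i$ form a regular sequence generating $\fm$. Its associated graded ring is a quotient of $\K[\bar\xi_1,\dots,\bar\xi_h]/(\bar\xi_1^m,\dots,\bar\xi_h^m)$, which has the same length. So the two are equal, and the initial form of every non-zero element of $(\xi_1^m,\dots,\xi_h^m)$ lies in $(\bar\xi_1^m,\dots,\bar\xi_h^m)$.
\end{proof}

Let $P:=(\R P^{2m-1})^h$, and let $\ell_i$ be the tautological real line bundle of the $i$-th factor. The bundles $\ell_i\otimes\C$ are classified by a map from $P$ to $K:=(\C P^\infty)^h$. It induces a homomorphism
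$$A:=E^0[[x_1,\dots,x_h]]=E^0(K)\longrightarrow E^0(P),\qquad x_i\mapsto e(\ell_i\otimes\C).$$

\begin{lem}\label{detect}
If $\Psi\in A$ maps to zero in $E^0(P)$, then $\Psi(\xi_1,\dots,\xi_h)$ lies in the ideal $(\xi_1^m,\dots,\xi_h^m)$ of $\cD$.
\end{lem}

\begin{proof}
The map $A\to\cD$ with $x_i\mapsto\xi_i$ is a surjection of regular local rings of dimensions $2h$ and $h$. Its kernel is therefore generated by a regular sequence of length $h$. Adjoining $x_1^m,\dots,x_h^m$ gives a regular sequence $f_1,\dots,f_{2h}$, which generates the kernel $I$ of $A\to\cD/(\xi_1^m,\dots,\xi_h^m)$. Note that $x_i^m$ and $[2](x_i)$ lie in $I$. We must show that $\Psi\in I$.

For a space $Z$, write $E^Z$ for the function spectrum $F(Z_+,E)$. Then $R:=E^K$ is an even commutative $S$-algebra with $\pi_0R=A$. We work in the homotopy category of $R$-modules \cite{EKMM}. Let $R/f$ be the cofibre of multiplication by $f$, and set
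$$M:=R/f_1\wedge_R\dots\wedge_R R/f_{2h}.$$
By regularity, the natural map $R\to M$ induces the projection $A\to A/I$ on $\pi_0$.

Each $f_i$ is a non-zero-divisor, so $\pi_1(R/f_i)=0$. An endomorphism of $R/f_i$ is thus determined by its composite with $R\to R/f_i$. It follows that multiplication by $f_i$ is null on $R/f_i$, and hence on $M$. So every element of $I$ acts as zero on $M$.

Now let $Z$ be a space over $K$, and let $U$ be a complex vector bundle on $K$ with $e(U)\in I$. Let $Z'\to Z$ be the sphere bundle of the pull-back of $U$. The Thom isomorphism gives a cofibre sequence of $R$-modules
$$E^Z\xrightarrow{\ e(U)\ }E^Z\longrightarrow E^{Z'}.$$
For any $R$-module map $\psi:E^Z\to M$ we have $\psi\circ e(U)=e(U)\circ\psi=0$. So $\psi$ extends over $E^{Z'}$.

Let $H_i$ be the tautological line bundle on the $i$-th factor of $K$. The sphere bundle of $H_i^{\oplus m}$ over $\C P^\infty$ is homotopy equivalent to $\C P^{m-1}$, and the sphere bundle of $H_i^{\otimes2}$ over $\C P^{m-1}$ is $\R P^{2m-1}$. Thus $P$ is obtained from $K$ by forming $2h$ sphere bundles in succession, with Euler classes $x_i^m$ and $[2](x_i)$. We conclude that $R\to M$ factors through $E^P$. Hence the kernel of $A\to E^0(P)$ is contained in $I$.
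\end{proof}

\subsection{A degeneracy theorem}

Let $\alpha(\kappa)$ denote the number of ones in the binary expansion of $\kappa$. By Legendre's formula, the exponent of $2$ in the multinomial coefficient $\binom{q}{q_1,\dots,q_h}$ is $\sum_i\alpha(q_i)-\alpha(q)$. For $\kappa\geq1$ define
\begin{equation}\label{nub}
\nu:=h\,\alpha(\kappa)-\alpha(h\kappa),\qquad b:=2^{h-1}\nu+h .
\end{equation}
Thus $\binom{h\kappa}{\kappa,\dots,\kappa}$ is an odd multiple of $2^\nu$.

\begin{lem}\label{digits}
Let $T$ be a power of two dividing $\kappa$. Suppose that $q_1+\dots+q_h=h\kappa$, that $|q_i-\kappa|<T$ for all $i$, and that the $q_i$ are not all equal. Then $2^{\nu+1}$ divides $\binom{h\kappa}{q_1,\dots,q_h}$.
\end{lem}

\begin{proof}
For $0<c<T$ we have $\alpha(\kappa+c)=\alpha(\kappa)+\alpha(c)>\alpha(\kappa)$, and
$$\alpha(\kappa-c)=\alpha(\kappa-T)+\alpha(T-c)\geq\alpha(\kappa-T)+1\geq\alpha(\kappa).$$
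At least one $q_i$ exceeds $\kappa$, so $\sum_i\alpha(q_i)>h\,\alpha(\kappa)$.
\end{proof}

\begin{prop}\label{degeneracy}
Let $q=h\kappa$, where $\kappa\geq1$ is divisible by a power of two $T\geq(h-1)b$. Let
$$\phi:\R^N\to L_1\oplus\dots\oplus L_q\oplus\R^{N'}$$
be a map of real vector bundles over $Y_q$ with $2q+N'-N\leq 2(\kappa-b)$. Then $\dim\ker\phi_t\geq h$ for some $t\in Y_q$.
\end{prop}

\begin{proof}
The kernels do not change if we add the identity of a trivial bundle to $\phi$, or enlarge the target by a trivial summand. So we may assume that $N=2m$ with $m\geq q+b$, and that the target is the complex bundle
$$U:=L_1\oplus\dots\oplus L_q\oplus\C^{\,m+\kappa-b-q}.$$
Over $Y_q\times P$, restricting $\phi$ to $\ell_i\subset\R^{2m}$ gives a section of $\ell_i\otimes U$. The inner product on $\R^{2m}$ gives a section of $\ell_i\otimes\ell_j\subset\ell_i\otimes\ell_j\otimes\C$. Together they form a section of the complex bundle
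\begin{equation}\label{bundle}
\bigoplus_{i=1}^h(\ell_i\otimes U)\ \oplus\ \bigoplus_{i<j}(\ell_i\otimes\ell_j\otimes\C).
\end{equation}
A zero of this section is a point $t$ together with $h$ mutually orthogonal lines in $\ker\phi_t$. It therefore suffices to show that the Euler class of (\ref{bundle}) is non-zero.

Put $e_s:=e(L_s)$. It is pulled back from a generator of $\tilde E^0(S^2)$ by collapsing the $s$-th factor onto its top cell. So $e_s^2=0$, and the products of distinct $e_s$ are part of a basis of $E^*(Y_q\times P)$ over $E^*(P)$. Moreover
$$x_i+_Fe_s=x_i+w(x_i)e_s,\qquad w(x):=\frac{\partial F}{\partial y}(x,0)\in 1+xE^0[[x]].$$
With $\Delta:=\prod_{i<j}(x_i+_Fx_j)$, the Euler class of (\ref{bundle}) is
$$\Delta\cdot\prod_{i=1}^h\Big(x_i^{\,m+\kappa-b-q}\prod_{s=1}^q\big(x_i+w(x_i)e_s\big)\Big).$$
Set $y_i:=x_i/w(x_i)$. The coefficient of $e_1\cdots e_q$ is the image in $E^0(P)$ of a unit times
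\begin{align*}
\Psi&:=\Delta\cdot\prod_iy_i^{\,m+\kappa-b-q}\cdot\Big(\sum_i\prod_{j\neq i}y_j\Big)^{q}\\
&\phantom{:}=\Delta\cdot\sum_{q_1+\dots+q_h=q}\binom{q}{q_1,\dots,q_h}\prod_iy_i^{\,m+\kappa-b-q_i}.
\end{align*}

Substitute $x_i=\xi_i$, keeping the names $\Psi$, $\Delta$, $y_i$ for the resulting elements of $\cD$. By Lemma \ref{detect}, it is enough to prove that $\Psi\notin(\xi_1^m,\dots,\xi_h^m)$. Each $y_i$ is a unit times $\xi_i$, and $\mathrm{in}(y_i)=\bar\xi_i$. So any term with some $q_i\leq\kappa-b$ lies in this ideal, and we discard it. In the remaining terms $q_i-\kappa>-b$ for all $i$. These differences sum to zero, so $|q_i-\kappa|<(h-1)b\leq T$.

Every monomial in the sum has total degree $h(m-b)$ in the $y_i$. By Lemma \ref{digits}, the remaining terms therefore add up to
$$\Psi'=2^\nu\Delta\cdot\Big(c\prod_iy_i^{\,m-b}+2\Theta\Big),$$
where $c$ is an odd integer and $\Theta\in\fm^{h(m-b)}$. Since $2\in\fm$, we get
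$$\mathrm{in}(\Psi')=\mathrm{in}(2)^\nu\cdot\prod_{i<j}(\bar\xi_i+\bar\xi_j)\cdot\prod_i\bar\xi_i^{\,m-b}.$$
By (\ref{two}) and (\ref{nub}), this non-zero polynomial has degree
$$2^{h-1}\nu+(h-1)+(m-b)=m-1$$
in each variable. Lemma \ref{initial} shows that $\Psi'$, and hence $\Psi$, is not in $(\xi_1^m,\dots,\xi_h^m)$.
\end{proof}

\section{Real special divisors}\label{results}

\subsection{Existence}

Define $c_1:=24$ and $c_r:=2^{r+1}(r+1)^2(2r+1)$ for $r\geq2$.

\begin{thm}\label{main}
Let $(X,\tau)$ be a real curve of genus $g\geq2$, let $r\geq1$, and let $D$ be a real divisor of degree $d$ with $k$ odd circles. If
$$\rho(g,r,d)\geq k+c_r\log_2g,$$
then there is a real divisor $D'$ of degree $d$, with the same odd circles as $D$, such that $h^0(D')\geq r+1$.
\end{thm}

\begin{remark}
The curve need not be general and need not have real points. We have not tried to optimize the constants.
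\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Put $h:=r+1$ and $j:=g-d+r$, so that $\rho=g-hj$. If $j\leq0$, then $D'=D$ works by Riemann--Roch. Assume that $j\geq1$. Set $\beta:=2\log_2g$ if $h=2$, and $\beta:=2^{h-1}h\log_2g$ if $h\geq3$. The hypothesis reads
$$g-k\geq hj+(4h^2-2h)\beta .$$
Let $T$ be the least power of two with $T\geq(h-1)\beta$, so that $T<2(h-1)\beta$. Let $\kappa$ be the largest multiple of $T$ with $2h\kappa\leq g-k-2$. Then
$$2h\kappa>g-k-2-4h(h-1)\beta\geq hj-2+2h\beta .$$
In particular $\kappa\geq1$, and $2(\kappa-\beta)>j-1\geq j-h=g-d-1$.

Next we bound the integer $b$ of (\ref{nub}). Since $2\kappa+2\leq g$, we have
$$\alpha(\kappa)+1\leq\log_2(2\kappa+2)\leq\log_2g .$$
If $h=2$, then $\nu=\alpha(\kappa)$ and $b=2(\alpha(\kappa)+1)$. In general $b\leq2^{h-1}h(\alpha(\kappa)+1)$. So $b\leq\beta$ in all cases. Consequently $T\geq(h-1)b$ and $g-d-1\leq2(\kappa-b)$.

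Proposition \ref{model} with $q=h\kappa$ now gives a family $D_t$ and a bundle map $\phi$ to which Proposition \ref{degeneracy} applies. For some $t$ we have $h^0(D_t)=\dim\ker\phi_t\geq h$, and we take $D'=D_t$.
\end{proof}

\begin{remark}
When $r=1$, the binary digits of $\kappa$ are a shifted subset of those of $g-k-2$, so $\alpha(\kappa)\leq\alpha(g-k-2)$. Provided $g-k\geq 2$, the same proof therefore works with $\log_2g$ replaced by $\alpha(g-k-2)+1$. The error term is then bounded along any sequence on which $g-k-2$ has boundedly many ones in its binary expansion.
\end{remark}

\subsection{Sharpness}

The term $k$ in Theorem \ref{main} is necessary.

\begin{prop}\label{sharp}
Let $(g,n,a)$ be a type with $n\geq1$, let $0\leq k\leq n$, and suppose that $\rho(g,r,d)<k':=\min(k,n-1)$. Then there is a real curve of this type, with a set of $k$ real circles, such that every real divisor of degree $d$ having these odd circles has $h^0\leq r$.
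\end{prop}

\begin{proof}
The type $(g-k',n-k',a)$ occurs, and
$$\rho(g-k',r,d-k')=\rho(g,r,d)-k'<0 .$$
By Lemma \ref{general}, there is a real curve $X'$ of that type on which every line bundle of degree $d-k'$ has $h^0\leq r$. Choose $k'$ conjugate pairs of non-real points of $X'$, and identify the two points of each pair. This gives an integral nodal real curve $X_0$ of arithmetic genus $g$.

Nodes can be smoothed independently over $\R$. So $X_0$ lies in a real algebraic family of integral projective curves $X_\epsilon$, with local analytic equation $u^2+v^2=\epsilon$ at each node. For small $\epsilon>0$, each node is replaced by a small real circle, and $X_\epsilon/\tau$ is $X'/\tau$ with $k'$ discs removed. Hence $X_\epsilon$ has type $(g,n,a)$. We claim that for small $\epsilon>0$, every real divisor of degree $d$ on $X_\epsilon$ that is odd on all the small circles has $h^0\leq r$. This suffices, since we can choose the set of $k$ circles to contain the small ones.

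Suppose instead that such divisors $D_\epsilon$ with $h^0>r$ exist for a sequence $\epsilon\to0^+$. As $X'$ has real points, we may assume after an \'etale base change that the family has a real section through its smooth locus. The relative compactified Jacobian of degree $d$ is then projective over the base and carries a universal sheaf defined over $\R$ \cite{AK}. A subsequence of the $\cO(D_\epsilon)$ converges to a real torsion free sheaf $\mathcal G$ of rank one on $X_0$, and $h^0(\mathcal G)>r$ by semicontinuity.

If $\mathcal G$ were locally free at a node, then the universal sheaf would have a real local generator there. This would trivialize $\cO(D_\epsilon)^\tau$ along the corresponding small circle, which is odd. So $\mathcal G$ is locally free at none of the nodes. It is therefore the direct image of a line bundle on $X'$, of degree $d-k'$ and with $h^0>r$. This contradicts the choice of $X'$.
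\end{proof}

\subsection{Real gonality}

\begin{cor}\label{gonality}
Every real curve of genus $g\geq2$ has a real divisor with $h^0\geq r+1$ of degree less than
$$\frac{r}{r+1}\,g+\frac{c_r}{r+1}\log_2g+r+2 .$$
In particular, the largest real gonality among the curves of any given type $(g,n,a)$ is at least $\lfloor(g+3)/2\rfloor$ and less than $\frac12g+12\log_2g+3$.
\end{cor}

\begin{proof}
Let $d$ be the least even integer with $\rho(g,r,d)\geq c_r\log_2g$. It satisfies the stated bound. Apply Theorem \ref{main} to a sum of $d/2$ conjugate pairs of non-real points, for which $k=0$. When $r=1$, the ratio of two independent invariant sections is a real map to $\C P^1$ of degree at most $d$. The lower bound is Lemma \ref{general}.
\end{proof}

We close with an application to the first non-zero Steklov eigenvalue $\sigma_1$ of a surface $\Sigma$ with boundary. If $\Sigma$ is orientable with $n$ boundary circles and $g=1-\chi(\Sigma)$, Fraser--Schoen \cite{FS} deduce from Gabard's theorem that $\sigma_1\cdot\mathrm{length}(\partial\Sigma)\leq\pi(g+n+1)$. Their argument works with any real pencil in place of Gabard's.

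\begin{cor}
Let $\Sigma$ be a compact connected Riemannian surface with non-empty boundary, orientable or not, and suppose that $g:=1-\chi(\Sigma)\geq2$. Then
$$\sigma_1\cdot\mathrm{length}(\partial\Sigma)<\pi\,(g+24\log_2g+6).$$
\end{cor}

\begin{proof}
The conformal structure identifies $\Sigma$ with $X/\tau$ for a real curve $X$ of genus $g$. Let $f:X\to\C P^1$ be a real map of least degree, and identify $\R P^1$ with the unit circle. The image under $f$ of the length measure of $\partial\Sigma$ has no atoms. By Hersch's lemma, used as in \cite{FS}, we may compose $f$ with a M\"obius transformation of the disc so that this measure has its centre of mass at the origin.

Let $\Pi(z):=z$ for $|z|\leq1$ and $\Pi(z):=1/\bar z$ otherwise. Then $\Pi\circ f$ descends to a Lipschitz map $\Sigma\to\R^2$. It has norm one and mean zero on $\partial\Sigma$. By conformal invariance, its Dirichlet integral is $2\pi\deg f$. Using its two coordinates as test functions gives $\sigma_1\cdot\mathrm{length}(\partial\Sigma)\leq2\pi\deg f$. Now apply Corollary \ref{gonality}.
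\end{proof}

\end{document}
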